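\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{float}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{quest}{Question}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}

\title{A Brieskorn sphere that bounds infinitely many contractible 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Brieskorn sphere $\Sigma(2,3,13)$ bounds infinitely many pairwise nondiffeomorphic contractible 4-manifolds. Consequently, one of Mazur's original manifolds has infinitely many smooth structures, and $S^5$ has infinitely many pseudofree circle actions that are topologically but not smoothly conjugate.
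\end{abstract}

\maketitle

\section{Introduction}

By Freedman \cite{Fre82}, a compact contractible 4-manifold is determined up to homeomorphism by its boundary. The smooth analogue fails relative to the boundary, as Akbulut's cork shows \cite{Akb91}. Akbulut and Ruberman \cite{AR16} showed that it also fails absolutely, and Hayden, Mark and Piccirillo \cite{HMP21} found exotic pairs of Mazur manifolds. Applying \cite{AR16} to his infinite order corks, Gompf \cite{Gom17} obtained contractible manifolds with infinitely many smooth structures. More recently, Nakamura \cite{Nak25} constructed infinite exotic families of knot traces, and Teng \cite{Ten26} constructed infinite order corks that are Stein domains.

In these absolutely exotic contractible examples, the boundary is an output of the construction, and it is toroidal or hyperbolic. The classical boundaries of contractible manifolds, on the other hand, are Brieskorn spheres \cite{AK79,CH81}. For instance, Akbulut and Kirby \cite{AK79} showed that one of Mazur's original manifolds has boundary $\Sigma(2,3,13)$.

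Whether a Brieskorn sphere determines its contractible filling smoothly has remained open. The issue is visible in the work of Mark and Tosun, who proved that this Mazur manifold is not Stein \cite{MT18} but noted that $\Sigma(2,3,13)$ might bound a different domain \cite[Section 1]{MT22}. Cavallo \cite{Cav26} used such Mazur manifolds to build exotic pairs with definite intersection form and $b_2>0$. We know of no example in the literature of a Brieskorn sphere with two nondiffeomorphic contractible fillings. Our main result provides infinitely many.

\begin{thm}
There are smooth, compact, contractible 4-manifolds $W_0,W_1,W_2,\dots$ with boundary $\Sigma(2,3,13)$ that are pairwise homeomorphic and pairwise nondiffeomorphic. Each is built from $B^4$ with two 1-handles and two 2-handles. In particular, the Mazur manifold bounded by $\Sigma(2,3,13)$ admits infinitely many smooth structures.
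\end{thm}

Having a Seifert fibered boundary leads to an application in dimension five.

\begin{defn}
A smooth circle action is \textit{pseudofree} if it has no fixed points and all but finitely many of its orbits are free.
\end{defn}

Pseudofree actions on $S^5$ are the subject of the Montgomery--Yang problem; see \cite{FS85,Kol08}. The existence of an exotic \textit{free} action on $S^5$ is equivalent to the existence of an exotic $\CP^2$. We obtain exotic actions with three exceptional orbits.

\begin{cor}
There are infinitely many smooth pseudofree circle actions on $S^5$, each with three exceptional orbits of orders $2$, $3$ and $13$, that are pairwise topologically conjugate but pairwise not smoothly conjugate.
\end{cor}

Our construction resembles the way Teng \cite{Ten26} modifies Gompf's cork. The cork is made from a core $(\text{punctured torus})\times I\times S^1$ by attaching handles and drilling out two disks. Teng divides the boundary of the core into an \textit{essential region}, where the twisting takes place, and a \textit{playground}. He observes that the drilled disks can be changed at will, as long as the essential region and the embedding in an elliptic surface are preserved. He uses this freedom to replace a disk by a satellite and so obtain Stein structures.

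We adopt his terminology and also change the disks, in our case to control the boundary 3-manifold. We slide the two disks around the playground and join them by a band. Let $N_k$ be the result of knot surgery on a cusp neighborhood along the $k$th twist knot. The band sum is a disk in $N_k$ with the same boundary as a section of the elliptic fibration, and $W_k$ is its complement. As a result, the knot-surgered rational elliptic surface splits as $Z\cup W_k$, where $Z$ is the plumbing in Figure \ref{fig-plumbing}. The theorem then follows from the Seiberg--Witten calculations of Fintushel and Stern \cite{FS98,FS06}.

\begin{figure}[H]
\centering
\begin{tikzpicture}[scale=1.1]
\draw (-2,0)--(6,0);
\draw (0,0)--(0,-0.9);
\foreach \x in {-2,-1,0,1,2,3,4,5}{\fill (\x,0) circle (2pt); \node[above] at (\x,0.05) {$-2$};}
\fill (6,0) circle (2pt); \node[above] at (6,0.05) {$-3$};
\fill (0,-0.9) circle (2pt); \node[right] at (0.05,-0.9) {$-2$};
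\end{tikzpicture}
\caption{The plumbing $Z$. The nine spheres of square $-2$ form an $\widetilde E_8$ fiber.}
\label{fig-plumbing}
\end{figure}

The closest precedent for our disk is in \cite{FS06}. There, a genus one Seifert surface of the twist knot is compressed using two \textit{parallel} vanishing cycles, which gives an immersed sphere of square $-1$ with one double point. We use the same Seifert surface, but with the two \textit{dual} vanishing cycles of a cusp, and we obtain an embedded sphere of square $-3$. Since a cusp is all that we need, the $\widetilde E_8$ fiber is left intact.

Our construction does not apply directly to the other two Brieskorn spheres of \cite{AK79}.

\begin{quest}
Do $\Sigma(2,5,7)$ and $\Sigma(3,4,5)$ also bound infinitely many smooth contractible 4-manifolds?
\end{quest}

\subsection{Organization of the paper.}

Section \ref{sec-setup} sets up coordinates on $N_k$ and locates Gompf's core and disks in it. Section \ref{sec-disk} constructs the disk and identifies $\partial W_k$. Section \ref{sec-contractible} shows that $W_k$ is contractible. Section \ref{sec-exotic} distinguishes the $W_k$ and deduces the corollary.

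\section{Knot surgery on a cusp in coordinates}\label{sec-setup}

Throughout, $S^1=\mathbb R/\Z$, the symbol $\nu$ denotes a small open tubular neighborhood, and corners are smoothed without comment.

\subsection{The twist knot exteriors}\label{sub-twist}

Let $\Sigma$ be a torus with an open disk removed, and fix $x_0\in\partial\Sigma$. Let $\alpha$ and $\gamma$ be simple closed curves in its interior that meet transversely in one point. Let $A$ be a thin closed annular neighborhood of $\alpha$, and let $P=\Sigma-\operatorname{int}A$, a pair of pants.

Choose standard generators $a,g$ of $\pi_1(\Sigma,x_0)$, parallel to $\alpha$ and $\gamma$, so that the boundary loop is $\lambda=aga^{-1}g^{-1}$. We take $a$ to lie in $P$ and to cross $\gamma$ once. The Dehn twists along $\alpha$ and $\gamma$ act by
\[
(a,g)\mapsto(a,ga^{\pm1})\qquad\text{and}\qquad(a,g)\mapsto(ag^{\pm1},g),
\]
respectively. Let $R$ be the twist along $\gamma$ with $R_*(a)=ag^{-1}$. We support $R$ in a thin annulus that is parallel to $\gamma$, disjoint from $\gamma$, and crossed once by $a$. Thus $R$ is the identity near $\gamma$.

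Put $\beta=R(\alpha)$ and $b=R_*(a)^{-1}=ga^{-1}$. Orient $\alpha,\beta,\gamma$ like $a,b,g$. Then
\begin{equation}\label{eq-basis}
[\gamma]=[\alpha]+[\beta],\qquad \lambda=aba^{-1}b^{-1}.
\end{equation}

Define
\[
M=\big(\Sigma\times[0,1]\ \cup\ P\times[1,2]\big)\big/\,(x,2)\sim(R(x),0).
\]
This is the mapping torus of $R$ with the solid torus $A\times[1,2]$ drilled out. It has two boundary tori. One of them contains $\partial\Sigma$ and the circle $t=\{x_0\}\times[0,2]$. Let $E_k$ be the Dehn filling of this torus along the slope $t+k\,\partial\Sigma$, where $\partial\Sigma$ is oriented as in the next proof.

\begin{lemma}\label{lem-twist}
The manifold $E_k$ is the exterior of a twist knot $K_k\subset S^3$ with Alexander polynomial $kT-(2k-1)+kT^{-1}$. The curves $\alpha\times\{1\}$ and $\beta\times\{0\}$ are meridians, and the longitude is $\ell=\partial\big((\gamma\cap A)\times[1,2]\big)$.
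\end{lemma}

\begin{proof}
View $T^3$ as $0$-surgery on the Borromean rings. The three surgery cores are disjoint coordinate circles. Their linear pushoffs are the meridians of the rings, and their meridians are the longitudes of the rings.

The manifold $M$ is obtained from $T^3$ by drilling out the circles in the directions of $t$ and $\alpha$, and performing a $\pm1$ surgery on the circle in the direction of $\gamma$. Hence $E_k$ is the exterior of one ring after $\pm1$ and $\pm1/k$ surgery on the other two. This is a twist knot with Alexander polynomial $1\pm k(T-2+T^{-1})$. We orient $\partial\Sigma$ so that the last sign is $+$. Finally, $\alpha\times\{1\}$ and $\beta\times\{0\}$ are linear pushoffs of the drilled circle $\alpha$, and $\ell$ is its meridian.
\end{proof}

\subsection{The closed manifolds}\label{sub-closed}

The rational elliptic surface $E(1)$ has an elliptic fibration with one $\widetilde E_8$ fiber, two fishtail fibers, and a section of square $-1$ \cite{SSS07}. Write $E(1)=N\cup Z_0$, where $Z_0$ is a neighborhood of the $\widetilde E_8$ fiber. Thus $Z_0$ is the plumbing of the nine $(-2)$-spheres in Figure \ref{fig-plumbing}. The section meets $Z_0$ in a disk $D_0$ normal to the last sphere of the long leg.

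The other piece $N$ is a cusp neighborhood \cite{GS99}. It is obtained from $T^2\times D^2$ by attaching 2-handles along simple closed curves in two different tori $T^2\times\{\text{pt}\}$ of the boundary. The curves have algebraic intersection number $\pm1$ in $T^2$, and the framings are $-1$ relative to these tori. The section meets $N$ in a disk $\{p\}\times D^2$, and the curves miss $p$. Any two such pairs of curves are related by isotopies in $T^2-\{p\}$ and a diffeomorphism of $(T^2,p)$, so we may use any pair we like.

Fix distinct nonzero points $\theta_+,\theta_-\in S^1$. Fix also a smooth map $f\colon\Sigma\to S^1$ that vanishes near $A\cup\partial\Sigma$ and has degree $\varepsilon=\pm1$ on $\beta$. The sign $\varepsilon$ will be chosen in Lemma \ref{lem-relations}. In $\partial E_k\times S^1$, consider the curves
\begin{equation}\label{eq-curves}
\{(x,1,\theta_+):x\in\alpha\}\qquad\text{and}\qquad\{(x,0,\theta_-+f(x)):x\in\beta\}.
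\end{equation}
They lie in two parallel tori of the form $(\text{meridian})\times S^1$, and their classes form a basis for the homology of such a torus. They also miss $\ell\times\{0\}$, because $f$ vanishes at the point $\beta\cap\gamma=\alpha\cap\gamma$.

Identify $\partial E_k\times S^1$ with $T^2\times\partial D^2$ as products, with $(\text{meridian})\times S^1$ corresponding to $T^2$ and $\ell\times\{0\}$ to $\{p\}\times\partial D^2$. Orient $E_k\times S^1$ accordingly, and take \eqref{eq-curves} as the attaching curves of the two handles of $N$. Call these handles $h_+$ and $h_-$, in the order listed. Put
\[
N_k=(E_k\times S^1)\cup h_+\cup h_-,\qquad X_k=N_k\cup Z_0.
\]
Then $\partial N_k=\partial N$, and $X_k$ is the result of knot surgery on a fiber of $E(1)$ using $K_k$. We will use the following result.

\begin{thrm}[Fintushel--Stern \cite{FS98,FS06}]\label{thm-FS}
The small perturbation Seiberg--Witten invariant of $X_k$ has absolute value $|k|$ on the fiber class and on its negative, and it vanishes on all other classes. In particular, the manifolds $X_k$ with $k\geq0$ are pairwise nondiffeomorphic.
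\end{thrm}

\subsection{Gompf's core and its two disks}\label{sub-core}

From now on we replace the circle coordinate $\theta$ by $\theta-f(x)$, on both $\Sigma\times[0,1]\times S^1$ and $P\times[1,2]\times S^1$. In the new coordinates, the level $2$ is glued to the level $0$ by
\begin{equation}\label{eq-gluing}
\Psi(x,\theta)=\big(R(x),\ \theta+f(x)-f(R(x))\big).
\end{equation}
This map is the identity when $x$ is outside the support of $R$, and in particular when $x$ is near $\gamma$ or $\partial\Sigma$. The curve $\ell\times\{0\}$ is unchanged.

The handles $h_+$ and $h_-$ are now attached along $\alpha\times\{1\}\times\{\theta_+\}$ and $\beta\times\{0\}\times\{\theta_-\}$. We call a copy of $\Sigma$ with the other coordinates fixed a \textit{page}. For a curve in a page, the page framing is the one given by $\partial_\theta$. Both handles have framing $-1$ relative to it.

Let
\[
L=(\Sigma\times[0,1]\times S^1)\cup h_+\cup h_-\ \subset N_k.
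\]
In these coordinates $L$ depends on neither $k$ nor $f$. Its boundary has three parts. The essential region is $\partial\Sigma\times[0,1]\times S^1$. The playground consists of the two faces $\partial_+L$ and $\partial_-L$, obtained from $\Sigma\times\{1\}\times S^1$ and $\Sigma\times\{0\}\times S^1$ by surgery on the attaching curves.

Following \cite[Section 2]{Gom17}, define two disjoint properly embedded disks in $L$ by
\[
D_+=(\text{core of }h_+)\cup(\alpha\times[0,1]\times\{\theta_+\}),\qquad
D_-=(\text{core of }h_-)\cup(\beta\times[0,1]\times\{\theta_-\}).
\]
Note that $\partial D_+\subset\partial_-L$ and $\partial D_-\subset\partial_+L$. Each disk has normal Euler number $-1$ relative to the page framing of its boundary.

\begin{lemma}[Gompf \cite{Gom17}]\label{lem-gompf}
We have $L-\nu(D_+\cup D_-)\cong H\times[0,1]$, by a diffeomorphism that preserves the coordinates away from the handles and the disks. Here $H$ is obtained from $\Sigma\times S^1$ by surgery on $\alpha\times\{\theta_+\}$ and $\beta\times\{\theta_-\}$, with coefficients $\pm1$ and $\mp1$ relative to the pages. The manifold $H$ is the exterior of the figure-eight knot.
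\end{lemma}

Indeed, attaching a handle to one end of a product and deleting its extended core has the effect of doing the surgery at every level. The two coefficients have opposite signs because the two ends induce opposite orientations on $\Sigma\times S^1$.

\section{The section circle bounds a disk in \texorpdfstring{$N_k$}{Nk}}\label{sec-disk}

We first move the two disks within the playground so that their boundaries become copies of $\gamma$.

\begin{lemma}\label{lem-slide}
There is an ambient isotopy of $L$, fixing the essential region, that carries $D_+$ and $D_-$ to disks $D_+'$ and $D_-'$ with
\[
\partial D_+'=\gamma\times\{0\}\times\{0\},\qquad \partial D_-'=\gamma\times\{1\}\times\{0\}.
\]
At each time, the boundary of each disk lies in a single page. Each of $D'_\pm$ has normal Euler number $-1$ relative to the page framing.
\end{lemma}

\begin{proof}
The face $\partial_+L$ is obtained from $\Sigma\times S^1$ by cutting along the page at $\theta_+$ and regluing by a Dehn twist along $\alpha$. The curve $\partial D_-$ is a copy of $\beta$ in the page at $\theta_-$. Push it through the pages until it crosses $\theta_+$. Depending on the direction in which we go around $S^1$, its class becomes $[\beta]+[\alpha]$ or $[\beta]-[\alpha]$. Choose the direction that gives $[\beta]+[\alpha]$.

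Homologous essential simple closed curves in a punctured torus are isotopic. By \eqref{eq-basis}, we can therefore isotope the curve to $\gamma$ within its page. Then push it to the page at $0$ without crossing $\theta_+$ again.

In the face $\partial_-L$, the same procedure carries the copy $\partial D_+$ of $\alpha$ across the twist along $\beta$ and turns it into $\gamma$. Extend both isotopies over small collars of the faces. Since the curves stay in pages, the page framings are preserved, and so are the relative Euler numbers.
\end{proof}

Next, we join the two disks by a band that runs through the complement of $L$. Let
\[
B=(\gamma\cap P)\times[1,2]\times\{0\},\qquad \Delta=D_+'\cup B\cup D_-'.
\]

\begin{prop}\label{prop-disk}
The surface $\Delta$ is a properly embedded disk in $N_k$ with boundary $\ell\times\{0\}$. The sphere $\Delta\cup D_0\subset X_k$ has square $-3$.
\end{prop}

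\begin{proof}
The set $\gamma\cap P$ is an arc, so $B$ is a rectangle. It meets $L$ only in its two ends. The end at level $1$ is an arc of $\partial D_-'$. Since $\Psi$ is the identity near $\gamma\times S^1$, the end at level $2$ is an arc of $\partial D_+'$. Hence $\Delta$ is a disk. Its boundary consists of the two sides of $B$ and the two remaining arcs of $\partial D'_\pm$, which are copies of $\gamma\cap A$. These four arcs form $\ell\times\{0\}$.

The vector field $\partial_\theta$ is normal to $B$ and gives the page framing along $\partial D_\pm'$. By Lemma \ref{lem-slide}, the normal Euler number of $\Delta$ relative to $\partial_\theta$ is $-2$. Along $\ell\times\{0\}=\{p\}\times\partial D^2$, the field $\partial_\theta$ gives the product framing, which extends over $\{p\}\times D^2\subset N$. The section has square $-1$, so $D_0$ has normal Euler number $-1$ relative to this framing. The total is $-3$.
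\end{proof}

Define
\[
W_k=N_k-\nu(\Delta).
\]
By Proposition \ref{prop-disk}, the union of $Z_0$ with the closed neighborhood of $\Delta$ is the plumbing $Z$ of Figure \ref{fig-plumbing}. Thus
\begin{equation}\label{eq-split}
X_k=Z\cup W_k.
\end{equation}
The three legs of $Z$ have continued fractions $2$, $3/2$ and $13/11$, and
\[
-2+\tfrac12+\tfrac23+\tfrac{11}{13}=\tfrac1{78}>0.
\]
So $\partial Z$ is the Seifert fibered homology sphere with multiplicities $2,3,13$, oriented oppositely to the singularity link \cite{NR78}. We conclude that $\partial W_k=\Sigma(2,3,13)$.

\section{The manifolds \texorpdfstring{$W_k$}{Wk} are contractible}\label{sec-contractible}

Write $L'=L-\nu(D_+'\cup D_-')$, which is diffeomorphic to $H\times[0,1]$ by Lemmas \ref{lem-gompf} and \ref{lem-slide}. Also let
\[
Q=(P\times S^1)-\nu\big((\gamma\cap P)\times\{0\}\big),
\]
and let $V_k\subset E_k$ be the filling solid torus. By construction,
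\begin{equation}\label{eq-pieces}
W_k=L'\ \cup\ (Q\times[1,2])\ \cup\ (V_k\times S^1).
\end{equation}

\begin{lemma}\label{lem-acyclic}
The manifold $W_k$ is acyclic. It has a handle decomposition with one 0-handle, two 1-handles and two 2-handles.
\end{lemma}

\begin{proof}
The product $E_k\times S^1$ has the homology of a torus, and $h_\pm$ are attached along a basis of its first homology. So the reduced homology of $N_k$ is a single copy of $\Z$, generated by a torus $F=(\text{meridian})\times S^1$. We may take $F$ in the level $P\times\{3/2\}\times S^1$, where it meets $\Delta$ once. Hence the map $H_2(N_k)\to H_2(N_k,W_k)\cong\Z$ is an isomorphism. The other relative groups vanish, so $W_k$ is acyclic.

For the second claim, note that $C=P-\nu(\gamma)$ is a collar of $\partial\Sigma$. The manifold $Q$ is $C\times S^1$ with one 3-dimensional 1-handle attached. The filling slope meets $\partial\Sigma$ once. Hence the union of $C\times[1,2]\times S^1$ and $V_k\times S^1$ is a copy of $T^2\times D^2$, attached to $L'$ along $T^2\times(\text{an arc in }\partial D^2)$. This does not change the diffeomorphism type of $L'$.

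What remains of \eqref{eq-pieces} is the product of the 1-handle with $[1,2]$, and it is attached as a 4-dimensional 2-handle. Finally, the figure-eight knot is a 2-bridge knot, so $H\times[0,1]$ is built from $B^4$ with two 1-handles and one 2-handle.
\end{proof}

Gompf's cork $C(1,1;-1)$ is likewise $H\times[0,1]$ with one 2-handle attached. There the attaching curve is a meridian, which lies in the playground. Here it passes through the essential region.

We turn to the fundamental group.

\begin{lemma}\label{lem-relations}
For one choice of the sign $\varepsilon$, the group $\pi_1(W_k)$ is generated by elements $a,b,c$ that satisfy
\begin{equation}\label{eq-relations}
cac^{-1}=ab,\qquad cbc^{-1}=bab,\qquad uau^{-1}=b^{-1}c
\end{equation}
for some element $u$ commuting with both $c$ and $\lambda=aba^{-1}b^{-1}$.
\end{lemma}

\begin{proof}
\textit{Step 1: the group of $H$.} A Dehn twist along $\alpha$ acts by $(a,g)\mapsto(a,ga^\eta)$ with $\eta=\pm1$, that is, by $(a,b)\mapsto(a,ba^\eta)$. Its conjugate by $R$ is the twist along $\beta$ with the same handedness. That twist fixes $b$ and sends $g$ to $gb^{-\eta}$, so it sends $a=b^{-1}g$ to $ab^{-\eta}$. Therefore
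\[
\tau_\alpha\colon(a,b)\mapsto(a,ba),\qquad \tau_\beta\colon(a,b)\mapsto(ab,b)
\]
are twists of opposite handedness.

By Lemma \ref{lem-gompf}, there is a direction around $S^1$ in which pushing a loop of $H$ across the pages at $\theta_+$ and $\theta_-$ applies $\tau_\alpha$ and $\tau_\beta$, respectively. Choose a base page $\theta_0\notin\{0,\theta_+,\theta_-\}$ from which, traveling in this direction, we meet $\theta_+$ before $\theta_-$. Regard $a$ and $b$ as loops in the base page, and let $c$ be the loop $\{x_0\}\times S^1$ traversed in the opposite direction.

Then $\pi_1(H)$ is generated by $a,b,c$, and conjugation by $c$ acts on $\langle a,b\rangle$ as $\tau_\beta\tau_\alpha$. This gives the first two relations in \eqref{eq-relations}. It also shows that $c$ commutes with $\lambda$. We identify $\pi_1(L')$ with $\pi_1(H)$ using Lemmas \ref{lem-gompf} and \ref{lem-slide}, with the arc $\{x_0\}\times[0,1]\times\{\theta_0\}$ serving as the base point. None of these choices depends on $f$.

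\textit{Step 2: generators.} The manifold $Q$ is connected, so van Kampen's theorem applied to \eqref{eq-pieces} shows that $\pi_1(W_k)$ is generated by $a,b,c$ and $t$. The filling makes $t$ a power of $\lambda$. So $a,b,c$ generate, and $t$ commutes with $c$ and $\lambda$.

\textit{Step 3: two loops in the playground.} We claim that in $\pi_1(L')$,
\begin{equation}\label{eq-loops}
[a\times\{1\}\times\{\theta_0\}]=c^mac^{-m},\qquad [R(a)\times\{0\}\times\{\theta_0\}]=c^nb^{-1}c^{-n}
\end{equation}
for some integers $m,n$.

The loop $a$ misses $A$, so its copies can be pushed through all the pages of $\partial_+L$, including the page at $\theta_+$. Run the isotopy of Lemma \ref{lem-slide} backwards. At the same time, push the loop through the pages so that it never lies in the page containing the boundary of the moving disk. At the end the disk is $D_-$, and we can push the loop back to $\theta_0$ without crossing $\theta_-$. There it represents $a$. During this process its base point has moved along $\{x_0\}\times S^1$, which proves the first equation. The second is proved in the same way in $\partial_-L$, since $R(a)$ misses $\beta$.

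\textit{Step 4: the third relation.} The loop $a\times\{\theta_0\}$ lies in $Q$. Pushing it across $Q\times[1,2]$ shows that $t^{-1}(c^mac^{-m})t$ is represented by the loop $\Psi(a\times\{\theta_0\})$ in the face $\partial_-L$.

By \eqref{eq-gluing}, this loop projects to $R(a)$, and it stays in the page at $\theta_0$ except along the one subarc lying over the support of $R$. Along that subarc it winds around $S^1$ with degree
\[
\deg (f|_a)-\deg (f|_{R(a)})=0-(-\varepsilon)=\varepsilon .
\]
Now $R(a)$ crosses $\gamma$ exactly once, and it does so outside this subarc. We can therefore slide the winding to the beginning or to the end of the loop without meeting $\partial D_+'=\gamma\times\{0\}\times\{0\}$. Choose $\varepsilon$ so that the winding is $c$ rather than $c^{-1}$. By \eqref{eq-loops},
\[
t^{-1}c^m\,a\,c^{-m}t=c^nb^{-1}c^{-n}\cdot c\qquad\text{or}\qquad t^{-1}c^m\,a\,c^{-m}t=c\cdot c^nb^{-1}c^{-n}.
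\]
In both cases the right side is a conjugate of $b^{-1}c$ by a power of $c$. This gives the third relation, with $u$ a product of powers of $c$ and $t$.
\end{proof}

We fix this choice of $\varepsilon$ for the rest of the paper.

\begin{prop}\label{prop-contractible}
The manifold $W_k$ is contractible.
\end{prop}

\begin{proof}
By Lemma \ref{lem-acyclic}, it suffices to show that the relations of Lemma \ref{lem-relations} force $a=b=c=1$. The first two relations in \eqref{eq-relations} give
\begin{equation}\label{eq-conj}
a^{-1}ca=bc,\qquad b^{-1}cb=ca,\qquad c^{-1}bc=ba^{-1}.
\end{equation}
Put $a'=uau^{-1}=b^{-1}c$ and $b'=ubu^{-1}$. Since $b=a^{-1}cac^{-1}$ and $u$ commutes with $c$,
\[
b'=(a')^{-1}ca'c^{-1}=(c^{-1}bc)b^{-1}=ba^{-1}b^{-1},\qquad\text{and hence}\qquad cb'c^{-1}=a^{-1}b^{-1}.
\]
Conjugating $cbc^{-1}=bab$ by $u$ gives $cb'c^{-1}=b'a'b'$. This reads $a^{-1}b^{-1}=ba^{-1}b^{-2}cba^{-1}b^{-1}$, so
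\begin{equation}\label{eq-c}
c=b^2ab^{-2}.
\end{equation}
Since $u$ commutes with $\lambda$, we also have
\[
aba^{-1}b^{-1}=a'b'(a')^{-1}(b')^{-1}=b^{-1}(cb'c^{-1})b\cdot bab^{-1}=b^{-1}a^{-1}bab^{-1},
\]
which rearranges to
\begin{equation}\label{eq-square}
abab=ba^2 .
\end{equation}

Now let $y=bab^{-1}$. By \eqref{eq-c} we have $c=byb^{-1}$, so the second equation of \eqref{eq-conj} gives $c=ya^{-1}$. Equation \eqref{eq-square} reads $ayb^2=y^2b$. In summary,
\begin{equation}\label{eq-summary}
ba=yb,\qquad byb^{-1}=c=ya^{-1},\qquad b=y^{-1}a^{-1}y^2.
\end{equation}
We compute $a^{-1}ya$ in two ways. The first equation of \eqref{eq-conj}, with $c=ya^{-1}$, gives
\[
a^{-1}ya=by=y^{-1}a^{-1}y^3.
\]
Substituting the formula for $b$ into $byb^{-1}=ya^{-1}$ gives
\[
a^{-1}ya=y^2a^{-1}y^{-1}.
\]
Comparing the two, we find
\begin{equation}\label{eq-BS}
a^{-1}y^4a=y^3.
\end{equation}
Substituting the formula for $b$ into $ba=yb$ gives $a^{-1}y^2a=ya^{-1}y^2$. Squaring this and using \eqref{eq-BS}, we obtain $y^3=ya^{-1}y^3a^{-1}y^2$, that is, $y^3=a^2$. So $a$ commutes with $y^3$, and \eqref{eq-BS} becomes $y^4=y^3$. Hence $y=1$ and $a=1$. Then $b=c=1$ by \eqref{eq-summary}.
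\end{proof}

\section{Infinite families of smooth structures and circle actions}\label{sec-exotic}

\subsection{Contractible fillings}

We use \eqref{eq-split} to identify each $\partial W_k$ with $Y=-\partial Z=\Sigma(2,3,13)$. By Proposition \ref{prop-contractible} and Freedman's theorem \cite{Fre82}, the identity of $Y$ extends to a homeomorphism $W_j\to W_k$ for all $j$ and $k$. For the same reason, each $W_k$ is homeomorphic to the Mazur manifold of \cite{AK79} with boundary $Y$.

\begin{lemma}\label{lem-extend}
Every self-diffeomorphism of $\partial Z$ extends over $Z$.
\end{lemma}

\begin{proof}
The group of isotopy classes of self-diffeomorphisms of $\Sigma(2,3,13)$ has order two \cite{BO91}. Realize each vertex of $Z$ as the disk bundle of a line bundle over $\CP^1$, with the plumbing points on $\mathbb{RP}^1$. Complex conjugation then defines an involution of $Z$. On the boundary it reverses a regular Seifert fiber, which is a central element of infinite order in the fundamental group. So it represents the nontrivial isotopy class.
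\end{proof}

\begin{proof}[Proof of the main theorem]
The boundary of $W_k$ was identified in Section \ref{sec-disk}, and its handle decomposition is given by Lemma \ref{lem-acyclic}. We have just seen that the $W_k$ are contractible and pairwise homeomorphic.

Suppose that $W_j$ and $W_k$ are diffeomorphic, where $j,k\geq0$. By Lemma \ref{lem-extend} and \eqref{eq-split}, the diffeomorphism extends to a diffeomorphism $X_j\to X_k$. Theorem \ref{thm-FS} then gives $j=k$.
\end{proof}

\subsection{Circle actions on \texorpdfstring{$S^5$}{S5}}

The passage from contractible fillings of Seifert spheres to circle actions is classical; see \cite{FS85,Kol08}. We include the details needed to tell the actions apart.

\begin{proof}[Proof of the corollary]
In this proof we regard $S^1$ as the unit circle in $\mathbb C$. It acts on $Y$ by the Seifert action, whose exceptional orbits have orders $2$, $3$ and $13$. Define
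\[
S_k=(Y\times D^2)\cup(W_k\times S^1),
\]
where $(y,z)\in\partial W_k\times S^1$ is glued to $(z\cdot y,z)\in Y\times\partial D^2$. Let $S^1$ act diagonally on $Y\times D^2$, and on the second factor of $W_k\times S^1$. The gluing is equivariant. The resulting action is free except for three orbits in $Y\times\{0\}$, which have orders $2$, $3$ and $13$.

By van Kampen's theorem, $\pi_1(S_k)$ is a quotient of $\pi_1(W_k\times S^1)=\Z$, and a disk $\{y\}\times D^2$ kills the generator. The Mayer--Vietoris sequence shows that $S_k$ has the homology of $S^5$. Hence $S_k$ is diffeomorphic to $S^5$ \cite{Sma62}. A homeomorphism $W_j\to W_k$ that restricts to the identity of $Y$ induces an equivariant homeomorphism $S_j\to S_k$. So all of these actions are topologically conjugate.

The orbit space of $S_k$ is the union of $W_k$ and the mapping cylinder of the Seifert fibration $Y\to S^2$. This mapping cylinder is an orbifold with three singular points, and it is obtained from $Z$ by collapsing each leg to a point \cite{NR78,FS85}. Let $O_k$ be the quotient of the complement of invariant open tubular neighborhoods of the exceptional orbits. By \eqref{eq-split}, $O_k$ is the complement in $X_k$ of the three linear plumbings given by the legs. Its boundary components are, up to orientation, $L(2,1)$, $L(3,2)$ and $L(13,11)$. The rational intersection form of $O_k$ is positive definite of rank one, since $X_k$ has $(b_2^+,b_2^-)=(1,9)$ and the legs span a negative definite subspace of rank nine.

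Suppose that the actions on $S_j$ and $S_k$ are smoothly conjugate, where $j,k\geq0$. By the uniqueness of invariant tubular neighborhoods, we obtain a diffeomorphism $O_j\to O_k$. It preserves orientation because of the intersection form, and it preserves each boundary component because their fundamental groups differ.

By Bonahon's classification \cite{Bon83}, an orientation-preserving self-diffeomorphism of any of these three lens spaces is isotopic either to the identity or to complex conjugation. Both extend over the corresponding linear plumbing. Hence $X_j$ is diffeomorphic to $X_k$, and $j=k$ by Theorem \ref{thm-FS}.
\end{proof}

\end{document}
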